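\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\sO}{\mathscr O}
\newcommand{\sC}{\mathscr C}
\newcommand{\sF}{\mathscr F}
\newcommand{\sK}{\mathscr K}
\newcommand{\m}{\mathfrak m}
\newcommand{\dR}{\mathrm R}
\newcommand{\dL}{\mathrm L}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Frac}{Frac}

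\title{On the existence of invariant valuations for rational self-maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic~$0$. We show that every dominant rational self-map of a rationally connected variety over~$k$ has a closed fixed point in the Riemann--Zariski space. In particular, every $k$-endomorphism of the field $k(x_1,\dots,x_n)$ preserves a place with values in~$k$ and admits a real eigenvaluation. We also prove that invariant places lift along rationally connected fibrations, and we determine which self-maps of complex surfaces and uniruled threefolds have a periodic place.
\end{abstract}

\maketitle

\section{Introduction}

Favre and Jonsson~\cite{FJ} showed that the dynamics of a map can be studied through the valuations that it preserves. We address the question of whether such valuations exist for rational maps of arbitrary dimension.

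Let us state it precisely. A dominant rational self-map~$f$ of a variety~$X$ over~$k$ is the same as a $k$-endomorphism $\sigma=f^*$ of the field $F=k(X)$. An \emph{eigenvaluation} of~$\sigma$ is a nontrivial valuation $\nu:F^*\to\RR$, trivial on~$k^*$, such that $\nu\circ\sigma=c\nu$ for a real number $c>0$. We look for a finer object, from which an eigenvaluation can always be extracted.

\begin{definition*}
A \emph{place} of an extension~$F$ of~$k$ is a valuation ring~$V$ of~$F$ that contains~$k$ and has residue field~$k$. It is \emph{invariant} under~$\sigma$ if $\sigma^{-1}(V)=V$, and \emph{periodic} if it is invariant under~$\sigma^m$ for some $m\geq1$.
\end{definition*}

An invariant place assigns a value in $\PP^1(k)$ to every rational function~$a$, in such a way that $a$ and $a\circ f$ receive the same value.

The existence results known to us concern maps that are regular on a local or affine model. Favre and Jonsson~\cite{FJ} treat superattracting germs of~$(\CC^2,0)$ and polynomial maps of the plane, using a fixed point theorem on a real tree of semivaluations. Their method was extended to normal surface singularities by Gignac and Ruggiero~\cite{GR} and to affine surfaces by Abboud~\cite{Abboud}. In higher dimension, Dang and Favre~\cite{DF} construct eigenvaluations for proper polynomial maps whose dynamical degrees satisfy $\lambda_1^2>\lambda_2$. In each case the model singles out a space of valuations to work in. A rational map singles out no such space, and a topological fixed point theorem applied to all real valuations may only return the trivial one. To our knowledge, existence was open already for Cremona transformations of~$\PP^3$.

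We prove that an invariant place exists whenever the holomorphic Lefschetz number of~$f$ is nonzero (Theorem~\ref{th:global}). This settles the question for all dominant rational self-maps of rationally connected varieties, with no condition on the dimension or on the dynamical degrees. It also gives a periodic place whenever $\chi(X,\sO_X)\neq0$. We then show that every invariant place of the base of an equivariant rationally connected fibration lifts to the total space (Theorem~\ref{th:transition}). In contrast with the works just cited, we do not identify the eigenvalue~$c$ with a dynamical invariant. For rational maps it cannot in general be the first dynamical degree (see \S\ref{sec:eigenvalue}).

The method replaces the topology of valuation spaces by the cohomology of the structure sheaf, which does not change when a smooth model is blown up. The Woods Hole fixed point formula (\cite{AB}, \cite[Expos\'e~III, \S6]{SGA5}) then yields a fixed point of a correspondence on every model, and compactness yields a place. Related arguments occur in the study of zero-cycles. Wittenberg~\cite[Proposition~7.4]{Wit} reads coherent cohomology on the special fibre of a semistable model obtained after a ramified base change. Gambardella and Kartas~\cite{GK}, using a theorem of Kartas, pass from points on the special fibres of all models to a point of the generic fibre.

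The text is organized as follows. In \S\ref{sec:principle} we prove a fixed point principle over an arbitrary local base. We apply it to function fields in \S\ref{sec:global} and to germs in \S\ref{sec:local}. The lifting theorem occupies \S\ref{sec:transition}. In \S\ref{sec:surfaces} we combine these results into a necessary and sufficient condition for surfaces and uniruled threefolds. Finally, \S\ref{sec:questions} gathers examples and the questions that we leave open.

\medskip
\emph{Conventions.}
The field~$k$ is algebraically closed. It has characteristic~$0$, except in \S\ref{sec:principle}, where the characteristic is arbitrary. Varieties are integral. We write $\m_V$ for the maximal ideal of a local ring~$V$. We use Hironaka's resolution of singularities~\cite{Hironaka} for schemes of finite type over an excellent local ring containing~$\QQ$. We also use that $\dR p_*\sO_{Y'}=\sO_Y$ for every projective birational morphism $p:Y'\to Y$ of excellent regular schemes \cite[Theorem~1.1]{CR}.

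\section{A fixed point principle}
\label{sec:principle}

Let $R$ be a local domain containing~$k$, with maximal ideal~$\m$ and residue field~$k$. We do not assume that $R$ is noetherian, and we allow $R=k$. Let $F$ be a finitely generated extension of $\Frac(R)$. A $k$-endomorphism~$\sigma$ of~$F$ is \emph{local} if $\sigma(\m)\subset\m$. Since $R=k+\m$, this implies $\sigma(R)\subset R$.

A \emph{model} is an integral projective $R$-scheme~$Y$ whose function field is identified with~$F$ over~$R$. Its special fibre $Y_k=Y\otimes_Rk$ is a projective $k$-scheme. An element $a\in F$ is \emph{defined} on~$Y$ if, for every $y\in Y$, one of $a$ and $a^{-1}$ lies in~$\sO_{Y,y}$. A \emph{domination} is an $R$-morphism of models inducing the identity of~$F$.

\begin{definition}
\label{def:admissible}
A class $\sC$ of models is \emph{admissible} if:
\begin{enumerate}
\item for every finite subset $A\subset F$, there is a member of~$\sC$ on which all elements of~$A$ are defined;
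\item for every domination $p:Y'\to Y$ between members of~$\sC$, the natural map $\sO_{Y_k}\to\dR p_{k*}\sO_{Y'_k}$ is an isomorphism.
\end{enumerate}
\end{definition}

\begin{lem}
\label{lem:morphism}
Let $Y$ be a model and $\sigma$ a local endomorphism of~$F$. There is a finite set $A\subset F$ with the following property. If the elements of~$A$ are defined on a model~$Y'$, there is a unique morphism of schemes $q:Y'\to Y$ inducing~$\sigma$ on function fields, and $q$ restricts to a $k$-morphism $q_k:Y'_k\to Y_k$.
\end{lem}

\begin{proof}
Embed $Y$ in $\PP^N_R$, with generic point $(t_0:\dots:t_N)$. After dropping the zero coordinates, we may assume $t_i\in F^*$. Let $A$ consist of the elements $\sigma(t_i/t_j)$. If they are defined on~$Y'$, divisibility in any local ring of~$Y'$ is a total preorder on the~$\sigma(t_i)$. So for some~$j$, all the $\sigma(t_i/t_j)$ lie in that local ring. The $\sigma(t_i)$ therefore define a morphism $Y'\to\PP^N_R$ lying over the endomorphism $\Spec(\sigma)$ of $\Spec(R)$. It sends the generic point to that of~$Y$, hence factors through~$Y$, because $Y'$ is integral. It is unique because $Y$ is separated. The last assertion holds because $\sigma$ is $k$-linear and $\sigma(\m)\subset\m$.
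\end{proof}

Let $\sC$ be admissible. Lemma~\ref{lem:morphism}, applied to the identity of~$F$, shows that $\sC$ is directed by domination. Put
\[
H^i(\sC)=\varinjlim_{Y\in\sC}H^i(Y_k,\sO_{Y_k}).
\]
The transition maps are isomorphisms by~(2). Thus $H^i(\sC)$ is finite-dimensional, and it vanishes for large~$i$. For a local endomorphism~$\sigma$, the maps~$q_k^*$ define a $k$-linear endomorphism~$\sigma^*$ of $H^i(\sC)$. The uniqueness in Lemma~\ref{lem:morphism} shows that $\sigma^*$ is well defined and that $(\sigma^m)^*=(\sigma^*)^m$. Set
\[
L(\sigma,\sC)=\sum_i(-1)^i\tr\bigl(\sigma^*\mid H^i(\sC)\bigr)\in k.
\]

\begin{prop}
\label{prop:principle}
Let $\sC$ be an admissible class and $\sigma$ a local endomorphism of~$F$. If $L(\sigma,\sC)\neq0$, then $F$ has an invariant place that dominates~$R$.
\end{prop}

The proof rests on a form of the Woods Hole formula for correspondences between possibly singular schemes. It is a case of the coherent Lefschetz--Verdier formalism of \cite[Expos\'e~III, \S6]{SGA5}. We recall the argument.

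\begin{lem}
\label{lem:woodshole}
Let $p,q:C\to Z$ be two morphisms of projective $k$-schemes. Assume that $\sO_Z\to\dR p_*\sO_C$ is an isomorphism and that $p(c)\neq q(c)$ for all $c\in C(k)$. Then
\[
\sum_j(-1)^j\tr\bigl((p^*)^{-1}q^*\mid H^j(Z,\sO_Z)\bigr)=0.
\]
\end{lem}

\begin{proof}
Choose a closed immersion $i:Z\to P=\PP^N_k$. Consider the perfect complexes
\[
\sF=i_*\sO_Z,\qquad \sF^D=\dR\mathscr{H}om(\sF,\omega_P[N]),\qquad \sK=\dR(ip,iq)_*\sO_C.
\]
The first two live on~$P$ and the third on $P\times P$. The projection formula and the counit $\dL i^*i_*\sO_Z\to\sO_Z$ give a morphism
\[
u:\dR\mathrm{pr}_{1*}(\sK\otimes^{\dL}\mathrm{pr}_2^*\sF)=\dR(ip)_*\dL(iq)^*\sF\longrightarrow\dR(ip)_*\sO_C=\sF.
\]
By Grothendieck duality for~$\mathrm{pr}_1$, it corresponds to a morphism $\sK\to\sF\boxtimes\sF^D$. Composing with the unit $\sO_{P\times P}\to\sK$, we obtain a class
\[
\gamma\in H^0(P\times P,\sF\boxtimes\sF^D).
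\]
The K\"unneth formula and Serre duality identify this group with the group of endomorphisms of $\dR\Gamma(P,\sF)=\dR\Gamma(Z,\sO_Z)$. By naturality of the duality isomorphism, $\gamma$ is the composite
\[
\dR\Gamma(P,\sF)\longrightarrow\dR\Gamma(C,\dL(iq)^*\sF)\xrightarrow{\ u\ }\dR\Gamma(P,\sF),
\]
which is $(p^*)^{-1}q^*$.

The alternating trace of this endomorphism is the image of~$\gamma$ under the Serre duality pairing. It is computed by restricting~$\gamma$ along the diagonal $\Delta:P\to P\times P$, and then applying the evaluation $\sF\otimes^{\dL}\sF^D\to\omega_P[N]$ and the trace map of~$P$. By hypothesis the support of~$\sK$ misses the diagonal, so $\dL\Delta^*\sK=0$. Since $\gamma$ factors through~$\sK$, its restriction to the diagonal is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:principle}]
Let $\Sigma$ be the set of valuation rings of~$F$ that dominate~$R$, with arbitrary residue field. It is closed in the product space $\{0,1\}^F$, hence compact. For $a\in F$, let $\Sigma_a$ be the set of those $V\in\Sigma$ for which one of the following holds:
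\begin{itemize}
\item $a\in V$, $\sigma(a)\in V$ and $\sigma(a)-a\in\m_V$;
\item $a\notin V$ and $\sigma(a)\notin V$.
\end{itemize}
A nonzero element lies in~$\m_V$ exactly when its inverse does not lie in~$V$. Hence $\Sigma_a$ is closed.

We claim that $\bigcap_{a\in A}\Sigma_a\neq\varnothing$ for every finite set $A\subset F$. Choose $Y\in\sC$ on which the elements of~$A$ are defined. By Lemma~\ref{lem:morphism}, there is $Y'\in\sC$ with a domination $p:Y'\to Y$ and a morphism $q:Y'\to Y$ inducing~$\sigma$. The alternating trace of $(p_k^*)^{-1}q_k^*$ is $L(\sigma,\sC)\neq0$. Lemma~\ref{lem:woodshole} therefore provides $c\in Y'_k(k)$ with $p(c)=q(c)$. Call this point~$y$.

Let $V$ be a valuation ring of~$F$ dominating~$\sO_{Y',c}$. Then $V\in\Sigma$, and both the identity and~$\sigma$ map the maximal ideal of~$\sO_{Y,y}$ into~$\m_V$. Let $a\in A$. If $a\in\sO_{Y,y}$, then $a-a(y)$ and $\sigma(a)-a(y)$ lie in~$\m_V$. Otherwise $a^{-1}$ lies in the maximal ideal of~$\sO_{Y,y}$, so $a^{-1}$ and $\sigma(a)^{-1}$ lie in~$\m_V$. In both cases $V\in\Sigma_a$, which proves the claim.

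By compactness, some~$V$ lies in every~$\Sigma_a$. This means that $\sigma^{-1}(V)=V$ and that $\sigma$ induces the identity on the residue field~$\kappa$ of~$V$. As $k$ is algebraically closed, Chevalley's extension theorem gives a valuation ring of~$\kappa$ containing~$k$ with residue field~$k$. Its inverse image in~$V$ is a place of~$F$ that dominates~$R$. It is invariant because $\sigma$ acts trivially on~$\kappa$.
\end{proof}

\section{An application to rational self-maps}
\label{sec:global}

Let $X$ be a smooth projective variety over~$k$ and $f:X\dashrightarrow X$ a dominant rational map. Choose a smooth projective variety~$X'$ and a birational morphism $p:X'\to X$ such that $q=f\circ p$ is a morphism. The \emph{holomorphic Lefschetz number} of~$f$ is
\[
L(f)=\sum_i(-1)^i\tr\bigl(f^*\mid H^i(X,\sO_X)\bigr),\qquad\text{where }f^*=(p^*)^{-1}q^*.
\]

\begin{thm}
\label{th:global}
If $L(f)\neq0$, then $f$ has an invariant place.
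\end{thm}

\begin{proof}
Take $R=k$ and $F=k(X)$, and let $\sC$ be the class of smooth projective models. Condition~(1) of Definition~\ref{def:admissible} follows from resolution of singularities, and condition~(2) was recalled in the conventions. For $\sigma=f^*$ we have $L(\sigma,\sC)=L(f)$, so Proposition~\ref{prop:principle} applies.
\end{proof}

\begin{cor}
\label{cor:rc}
Suppose that $X$ has dimension $n\geq1$ and that $H^i(X,\sO_X)=0$ for all $i>0$. This holds for instance if $X$ is rationally connected. Then every dominant rational self-map of~$X$ has an invariant place. It also has an eigenvaluation whose eigenvalue is an algebraic number of degree at most~$n$.
\end{cor}

\begin{proof}
We have $L(f)=1$, so there is an invariant place~$V$. Let $v:F^*\to\Gamma$ be its valuation. The ordered vector space $\Gamma_\QQ=\Gamma\otimes\QQ$ is nonzero, and it has dimension at most~$n$ by Abhyankar's inequality. Since $\sigma^{-1}(V)=V$, the rule $v(a)\mapsto v(\sigma(a))$ defines an injective order-preserving endomorphism of~$\Gamma$. It extends to an order-preserving automorphism~$\theta$ of~$\Gamma_\QQ$.

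The convex subgroups of~$\Gamma_\QQ$ form a finite chain, so $\theta$ fixes each of them. Let $\Gamma'$ be the largest proper one. The quotient $\Gamma_\QQ/\Gamma'$ is archimedean, hence embeds in~$\RR$ as an ordered group, and $\theta$ acts on it as multiplication by a real number $c>0$. The composite $\nu:F^*\to\Gamma_\QQ/\Gamma'\subset\RR$ is then an eigenvaluation with eigenvalue~$c$. Finally, $c$ is a root of the characteristic polynomial of~$\theta$.
\end{proof}

\begin{cor}
\label{cor:chi}
If $\chi(X,\sO_X)\neq0$, every dominant rational self-map of~$X$ has a periodic place, of period at most $\sum_i\dim H^i(X,\sO_X)$.
\end{cor}

\begin{proof}
The morphism~$q$ is surjective and generically finite. In characteristic~$0$, this makes $q^*$ injective on $H^i(X,\sO_X)$, so $f^*$ is invertible. Let $\lambda_1,\dots,\lambda_r\in k^*$ be its distinct eigenvalues on $\bigoplus_iH^i(X,\sO_X)$, and let $m_j$ be the alternating sum of the multiplicities of~$\lambda_j$. Then
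\[
L(f^m)=\sum_jm_j\lambda_j^m\qquad\text{and}\qquad\sum_jm_j=\chi(X,\sO_X)\neq0.
\]
The matrix $(\lambda_j^m)_{1\leq j,m\leq r}$ is invertible. Hence $L(f^m)\neq0$ for some~$m$ with $1\leq m\leq r$, and Theorem~\ref{th:global} applies to~$f^m$.
\end{proof}

\section{Invariant places centred at a fixed point}
\label{sec:local}

The next theorem applies to local rings of varieties and to rings of formal or convergent power series. Its first case will be used in \S\ref{sec:surfaces}.

\begin{thm}
\label{th:local}
Let $R$ be an excellent normal local domain containing~$k$, with maximal ideal $\m\neq0$ and residue field~$k$. Let $\sigma$ be an injective local $k$-endomorphism of~$R$. Assume one of the following:
\begin{enumerate}
\item[(i)] $R$ is regular;
\item[(ii)] $R$ has rational singularities and $\sigma^j(\m)\subset\m^2$ for some $j\geq1$.
\end{enumerate}
Then $\Frac(R)$ has an invariant place that dominates~$R$.
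\end{thm}

\begin{proof}
Take $F=\Frac(R)$. Let $\sC$ be the class of regular models~$Y$ on which the ideal $\m\sO_Y$ is invertible, so that $D=Y_k$ is a Cartier divisor. Condition~(1) of Definition~\ref{def:admissible} follows from resolution of singularities. If $p:Y'\to Y$ is a domination in~$\sC$, then $Y'_k=p^*D$. Condition~(2) therefore follows from $\dR p_*\sO_{Y'}=\sO_Y$ and the projection formula. By Proposition~\ref{prop:principle}, it is enough to show that $L(\sigma,\sC)=1$.

In case~(i), the blow-up of~$\m$ belongs to~$\sC$ and its special fibre is a projective space. Thus $H^0(\sC)=k$ and $H^i(\sC)=0$ for $i>0$. The map $\sigma^*$ is the identity on~$k$, so $L(\sigma,\sC)=1$.

In case~(ii), fix $Y\in\sC$ and put $M^i=H^i(Y,\sO_Y(-D))$ for $i\geq1$. We have $H^0(Y,\sO_Y)=R$ and $H^i(Y,\sO_Y)=0$ for $i>0$. This gives an exact sequence and isomorphisms
\begin{equation}
\label{eq:M}
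0\to k\to H^0(\sC)\to M^1\to0,\qquad H^i(\sC)\simeq M^{i+1}\quad(i\geq1).
\end{equation}
In particular, the $R$-modules~$M^i$ have finite length. The images of the groups $H^i(Y,\sO_Y(-ND))$, for $N\geq1$, form an $\m$-good filtration of~$M^i$ \cite[3.3.2]{EGA3}. They are therefore zero for large~$N$.

Fix such an~$N$, and choose $m$ with $\sigma^m(\m)\subset\m^N$. Let $p,q:Y'\to Y$ induce the identity and~$\sigma^m$ respectively, with $Y'\in\sC$. Through~\eqref{eq:M}, the map $(\sigma^m)^*$ acts on~$M^i$ by way of the natural map
\[
q^*\sO_Y(-D)\longrightarrow\sO_{Y'}(-p^*D).
\]
This map factors through $\sO_{Y'}(-Np^*D)$, whose derived direct image under~$p$ is $\sO_Y(-ND)$. So $(\sigma^m)^*$ is zero on every~$M^i$. Only the subspace $k\subset H^0(\sC)$ contributes to the trace of~$\sigma^*$, and again $L(\sigma,\sC)=1$.
\end{proof}

\section{A lifting theorem for rationally connected fibrations}
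\label{sec:transition}

Theorem~\ref{th:global} gives no control over the position of the invariant place, and says nothing when the Lefschetz number vanishes. The following relative version does both.

\begin{thm}
\label{th:transition}
Let $E$ be a finitely generated extension of~$k$. Let $F$ be the function field of a smooth, projective, geometrically integral $E$-variety~$X$ with $H^i(X,\sO_X)=0$ for all $i>0$. Let $\sigma$ be a $k$-endomorphism of~$F$ such that $\sigma(E)\subset E$. Then every invariant place of~$E$ extends to an invariant place of~$F$.
\end{thm}

No hypothesis is made on the given place. It need not be discrete, and the self-map of the base need not be regular at its centre on any model. We shall therefore apply Proposition~\ref{prop:principle} over a valuation ring.

Following Abramovich and Karu~\cite{AK}, a morphism $W\to B$ of projective varieties is \emph{weakly semistable} if it is toroidal and flat with reduced fibres, and if $B$ is smooth. The toroidal structure includes a boundary divisor on~$B$. We use three results.
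\begin{enumerate}
\item[(a)] Let $W_1\to B_1$ be a surjective morphism of projective varieties with geometrically integral generic fibre. There are an alteration $B\to B_1$ and a modification~$W$ of the main component of $W_1\times_{B_1}B$ such that $W\to B$ is weakly semistable \cite[Theorem~0.3]{AK}.
\item[(b)] If $W\to B$ is weakly semistable, then $W$ has rational singularities. Let $B'\to B$ be an alteration, with $B'$ smooth and projective, such that the inverse image of the boundary has normal crossings. Then $W\times_BB'\to B'$ is weakly semistable \cite[Lemmas~6.1 and~6.2]{AK}.
\item[(c)] Let $\pi:W\to B$ be a surjective morphism of smooth projective varieties. If its geometric generic fibre~$G$ is connected and $H^i(G,\sO_G)=0$ for $i>0$, then $\dR\pi_*\sO_W=\sO_B$ \cite[Theorem~7.1]{Kollar86}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:transition}]
Let $V_0$ be an invariant place of~$E$. Choose an algebraic closure~$\bar E$ of~$E$ and a valuation ring~$R$ of~$\bar E$ above~$V_0$. Its residue field is~$k$. Extend $\sigma|_E$ to an endomorphism~$\bar\sigma$ of~$\bar E$. The valuation ring $\bar\sigma^{-1}(R)$ also lies above~$V_0$, so it equals $\tau(R)$ for some $\tau\in\mathrm{Gal}(\bar E/E)$. After replacing $\bar\sigma$ by $\bar\sigma\tau$, we may assume that $\bar\sigma^{-1}(R)=R$.

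Then $\sigma\otimes\bar\sigma$ is an endomorphism of the field $\bar F=F\otimes_E\bar E$, and it is local in the sense of \S\ref{sec:principle}. An invariant place of~$\bar F$ dominating~$R$ restricts to a place of~$F$ with the required properties. We now construct an admissible class of models of~$\bar F$ over~$R$.

Call a \emph{base} a smooth projective $k$-variety~$B$ whose function field is a finite extension of~$E$ inside~$\bar E$. A base receives a canonical morphism $\Spec(R)\to B$. The image~$b$ of the closed point lies in~$B(k)$. Let $\sC$ be the class of the schemes
\[
Y=W\times_B\Spec(R),
\]
where $B$ is a base and $W\to B$ is weakly semistable, with generic fibre birationally identified with $X\otimes_Ek(B)$. Such a scheme is flat over~$R$ and has integral generic fibre, so it is a model of~$\bar F$. Its special fibre is~$W_b$.

\begin{lem}
\label{lem:admissible}
The class $\sC$ is admissible.
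\end{lem}

\begin{proof}
A finite subset $A\subset\bar F$ lies in $F\otimes_EE_1$ for some finite extension~$E_1$ of~$E$. Choose a morphism of projective $k$-varieties $W_1\to B_1$ inducing the extension $E_1\subset F\otimes_EE_1$, such that the elements of~$A$ define morphisms $W_1\to\PP^1$. Applying~(a), we obtain a member of~$\sC$ on which they are defined. This proves condition~(1).

Now let $p:Y'\to Y$ be a domination in~$\sC$. Consider the bases~$B$ that dominate the two bases defining $Y$ and~$Y'$, and on which the inverse images of both boundaries have normal crossings. By resolution of singularities, they are cofinal among all projective varieties whose function field is a finite extension of~$E$ in~$\bar E$. In particular, $R$ is the filtered union of their local rings~$\sO_{B,b}$.

Over each such~$B$, statement~(b) shows that $Y$ and~$Y'$ come from weakly semistable families $W$ and~$W'$. By \cite[8.8.2]{EGA4}, we may choose~$B$ so that $p$ comes from a morphism $p_U:W'_U\to W_U$ over an open neighbourhood~$U$ of~$b$. This is a projective birational morphism between varieties with rational singularities. Hence $\dR p_{U*}\sO_{W'_U}=\sO_{W_U}$. Both varieties are flat over~$U$, so $W'_U$ and~$W_b$ are Tor-independent over~$W_U$. Base change to~$b$ gives $\dR p_{k*}\sO_{W'_b}=\sO_{W_b}$, which is condition~(2).
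\end{proof}

It remains to compute the cohomology of~$\sC$. Let $\pi:W\to B$ define a member of~$\sC$, and let $\widetilde W\to W$ be a resolution of singularities. The geometric generic fibre of $\widetilde W\to B$ is smooth and birational to $X\otimes_E\bar E$, so it satisfies the hypothesis of~(c). Since $W$ has rational singularities, we obtain $\dR\pi_*\sO_W=\sO_B$. As $\pi$ is flat, it follows that $\dR\Gamma(W_b,\sO_{W_b})=k$. Thus $L(\sigma\otimes\bar\sigma,\sC)=1$, and Proposition~\ref{prop:principle} completes the proof.
\end{proof}

\begin{cor}
\label{cor:mrc}
Let $f$ be a dominant rational self-map of a smooth projective variety~$X$. Let $g$ be the induced self-map of the base~$Z$ of the maximal rationally connected fibration of~$X$. Every invariant place of~$g$ is the restriction of an invariant place of~$f$. In particular, $f$ has an invariant place if and only if $g$ has one, and likewise for periodic places.
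\end{cor}

\begin{proof}
The subfield $k(Z)\subset k(X)$ is stable under~$f^*$ by \cite[IV.5.5]{Kollar96}. A smooth projective model of the generic fibre is rationally connected, so Theorem~\ref{th:transition} applies. Conversely, an invariant place of~$k(X)$ restricts to an invariant place of~$k(Z)$.
\end{proof}

\begin{example}
Consider a system of functional equations
\[
y_i(\varphi(z))=\Phi_i(z,y_1(z),\dots,y_n(z))\qquad(1\leq i\leq n),
\]
where $\varphi\in k(z)$ is nonconstant and the $\Phi_i\in k(z,y_1,\dots,y_n)$ are algebraically independent over~$k(z)$. This includes difference, $q$-difference and Mahler systems. Let $z_0\in\PP^1(k)$ be a fixed point of~$\varphi$. By Theorem~\ref{th:transition}, there is a place of $k(z,y_1,\dots,y_n)$ at which $z$ takes the value~$z_0$ and which is invariant under the substitution $z\mapsto\varphi(z)$, $y_i\mapsto\Phi_i$.
\end{example}

\section{Surfaces and uniruled threefolds}
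\label{sec:surfaces}

In this section $k=\CC$. A dominant rational self-map~$f$ of a smooth projective variety~$X$ induces a regular self-map $\Alb(f)$ of the Albanese torsor $\Alb(X)$.

\begin{thm}
\label{th:surfaces}
Let $X$ be a smooth projective complex variety whose maximal rationally connected fibration has a base of dimension at most~$2$. This includes all surfaces and all uniruled threefolds. A dominant rational self-map~$f$ of~$X$ has a periodic place if and only if $\Alb(f)$ has a periodic point.
\end{thm}

\begin{proof}
Suppose that $V$ is a place invariant under~$f^m$. The morphism $\Spec(V)\to\Alb(X)$ is equivariant, so the image of the closed point is fixed by $\Alb(f)^m$.

Conversely, assume that $\Alb(f)$ has a periodic point. The base of the maximal rationally connected fibration has the same Albanese torsor as~$X$, and it is not uniruled~\cite{GHS}. By Corollary~\ref{cor:mrc}, we may therefore assume that $X$ is not uniruled and has dimension at most~$2$. We may also take $X$ minimal. By Corollary~\ref{cor:chi}, we may assume $\chi(X,\sO_X)=0$. By Theorem~\ref{th:local}\,(i), it suffices to find a periodic orbit along which $f$ is regular.

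If $X$ is a curve of genus~$1$ or an abelian surface, then $f=\Alb(f)$ and we are done. In the remaining cases $X$ is a surface, and Noether's formula gives $K_X^2=c_2(X)=0$. By the classification of surfaces~\cite{Beauville}, either $X$ is bielliptic or it has Kodaira dimension~$1$.

\emph{Suppose that $X$ is bielliptic.} It contains no rational curve, so $f$ is a morphism. This morphism is \'etale because $K_X$ is torsion. The nef cone is spanned by the fibre classes of two fibrations, namely $\alpha:X\to\Alb(X)$ and $\beta:X\to\PP^1$. The map~$f^*$ preserves this cone and its first ray, hence also its second ray. So $\beta\circ f=h\circ\beta$ for some $h:\PP^1\to\PP^1$.

Since $f$ is \'etale, the multiplicity of the fibre of~$\beta$ over a point~$t$ divides that of the fibre over~$h(t)$. The multiple fibres of~$\beta$ form a finite nonempty set, which $f$ therefore maps into itself. One of them is periodic. Its reduction~$C$ is a curve that maps finitely onto $\Alb(X)$. The inverse image in~$C$ of a periodic point of $\Alb(f)$ is a finite nonempty set, stable under an iterate of~$f$. It contains a periodic point.

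\emph{Suppose that $X$ has Kodaira dimension~$1$.} Let $X\to B$ be its elliptic fibration. The map induced by~$f$ on~$B$ is an automorphism of finite order \cite[Theorem~A]{NZ}. After replacing $f$ by an iterate, we may assume that it is the identity. Choose a dense open subset $B^\circ\subset B$ over which the fibration is smooth and $f$ is regular. Suppose, for a contradiction, that $f$ has no periodic point over~$B^\circ$.

A self-map of a genus one curve without periodic points is a translation of infinite order. Hence $f$ is the translation by a section~$s$ of the Jacobian fibration $J\to B^\circ$, and no value of~$s$ is torsion. Since $c_2(X)=0$, every singular fibre of $X\to B$ is a multiple of a smooth curve. The $j$-invariant thus has no pole, and it is constant. After shrinking~$B^\circ$, we find a connected Galois \'etale cover $B'\to B^\circ$ over which $J$ becomes a product $A\times B'$, with $A$ an elliptic curve.

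The section~$s$ gives a morphism $B'\to A$ whose image contains no torsion point. This morphism must be constant, with value a point~$e$ of infinite order. The monodromy of~$J$ fixes~$e$, whereas a nontrivial group automorphism of~$A$ fixes only torsion points. So the monodromy is trivial, and the generic fibre of $X\to B$ is a torsor under~$A$. Let $N$ be the order of its class. Pushing the torsor out along multiplication by~$N$ gives a rational map $\psi:X\dashrightarrow A$ such that
\[
\psi\circ f=\psi+Ne.
\]
Since $\psi$ factors through $\Alb(X)$, the map $\Alb(f)$ has no periodic point. This contradicts our assumption.
\end{proof}

\section{Questions, examples and remarks}
\label{sec:questions}

\subsection{On the hypotheses}

Some condition on~$X$ is needed in Corollary~\ref{cor:chi}. Let $f$ be a translation of an abelian variety by a point that generates a Zariski dense subgroup. The centre of a periodic nontrivial valuation would be a periodic proper subvariety, and there is none.

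The $k$-linearity of~$\sigma$ is also needed. The automorphism of $\CC(x)$ that acts by conjugation on~$\CC$ and sends $x$ to $-1/x$ induces the antipodal map of the sphere. It fixes no place.

Finally, Corollary~\ref{cor:rc} does not extend to several commuting maps. The involutions $x\mapsto-x$ and $x\mapsto1/x$ of~$\PP^1$ have no common fixed point.

\subsection{The eigenvalue}
\label{sec:eigenvalue}

The proof of Corollary~\ref{cor:rc} shows that the eigenvalue of any eigenvaluation of a function field is algebraic. Bell, Diller and Jonsson~\cite{BDJ} have constructed a rational self-map of~$\PP^2$ whose first dynamical degree is transcendental. That map has an eigenvaluation by Corollary~\ref{cor:rc}, but none whose eigenvalue is its first dynamical degree.

\subsection{Open questions}

We leave three questions unanswered.
\begin{enumerate}
\item Does every dominant rational self-map of a simply connected smooth projective variety have a periodic place? Corollary~\ref{cor:chi} does not cover Calabi--Yau varieties of odd dimension.
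\item Does every finitely generated abelian subgroup of the Cremona group have a subgroup of finite index that preserves a place?
\item Does Theorem~\ref{th:global} have a proof in positive characteristic that avoids resolution of singularities? The proof given above is valid in any characteristic as soon as the smooth projective models of~$k(X)$ are cofinal.
\end{enumerate}

\end{document}
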